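\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fav}{Fav}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Irr}{\mathsf{Irr}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\ve}{\varepsilon}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The Buffon needle exponent for general self-similar sets]{Almost tilings and the Buffon needle exponent for general self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
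Let $E\subset\R^d$ be a self-similar set of integer similarity dimension $n$ which is not contained in an $n$-plane. We prove that the average volume of the $n$-dimensional orthogonal projections of the $r$-neighborhood of $E$ is at most
\[
C_\ve\,(\log 1/r)^{-1+\ve}\qquad\text{for every }\ve>0 .
\]
The ratios and the rotations are arbitrary, and no separation condition is assumed. Under the open set condition the exponent $1$ is optimal. The same bound holds for every uniformly non-flat $n$-Ahlfors-David regular subset of $\R^{n+1}$, connected or not. The main step is an estimate for the set of directions in which a measure projects as an approximate tiling.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In the recent preprint \cite{MU}, Marshall and Uriarte-Tuero showed that the Favard length of the $J$-th generation of the four-corner Cantor set equals $1/J$ up to a power of $\log J$. Their proof relies on the Riesz product attached to that set. The purpose of this article is to show that the exponent $1$ does not depend on any arithmetic structure, on the dimension, or on the separation between the pieces of the set.

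Let $0<n<d$ be integers. The \emph{Favard measure} of a compact set $E\subset\R^d$ is
\[
\Fav_n(E)=\int_{G(d,n)}\mathcal H^n(P_VE)\,dV,
\]
where $P_V$ is the orthogonal projection onto $V$ and $dV$ is the invariant probability on the Grassmannian. We denote by $E(r)$ the closed $r$-neighborhood of $E$. If $E$ is purely $n$-unrectifiable and $\mathcal H^n(E)<\infty$, the Besicovitch-Federer theorem gives $\Fav_n(E(r))\to0$ as $r\to0$. The Buffon needle problem, posed by Peres and Solomyak \cite{PS}, asks for the rate of this decay.

Write $J=\log(1/r)$. Mattila \cite{Mat} proved that
\begin{equation}\label{mattila}
\Fav_n(E(r))\geq c(E)\,J^{-1}\qquad\text{whenever }\mathcal H^n(E)>0.
\end{equation}
For the four-corner set, Bateman and Volberg \cite{BV} improved this to $J^{-1}\log J$. The first power bound from above, $J^{-1/6+\ve}$ for the same set, is due to Nazarov, Peres and Volberg \cite{NPV}. Their method was extended to product sets with rational digits in \cite{LZ} and \cite{BLV}, and to some one-dimensional product sets in $\R^d$ in \cite{Mar}. For planar sets generated by separated homotheties of equal ratio, Bond and Volberg \cite{BoV} obtained the bound $\exp(-c\sqrt{\log J})$. For each $\alpha<1$, a special self-similar set with decay $J^{-\alpha}$ is constructed in \cite{JMMR}, and the order $J^{-1}$ is known for several random models (see \cite{PS} and \cite{CDD}). Without self-similarity or randomness, the estimates of Tao \cite{Tao} and D\k{a}browski \cite{D2} are much weaker than a power of $J$.

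Our first result determines the exponent for self-similar sets.

\begin{theor}\label{thm_ss}
Let $E\subset\R^d$ be the attractor of finitely many contracting similarities whose ratios satisfy $\sum_ir_i^n=1$. Suppose that $E$ is not contained in an $n$-plane. Then, for every $\ve>0$,
\begin{equation}\label{main_est}
\Fav_n(E(r))\leq C\,(\log 1/r)^{-1+\ve},\qquad 0<r<1/2,
\end{equation}
with $C=C(E,\ve)$. If the open set condition holds, then $\Fav_n(E(r))=(\log 1/r)^{-1+o(1)}$.
\end{theor}

For instance, the average shadow of the $J$-th generation of the Sierpi\'nski tetrahedron, which is connected, has area $J^{-1+o(1)}$.

Recall that $E$ is $n$-AD-regular if $\mathcal H^n(E\cap B(x,r))\approx r^n$ for $x\in E$ and $0<r<\diam E$. We say that $E$ is \emph{uniformly non-planar} if there is $b>0$ such that none of these sets $E\cap B(x,r)$ lies in the $br$-neighborhood of a hyperplane. For $d=n+1$ this means that the $\beta$-numbers of $E$ are bounded below.

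\begin{theor}\label{thm_ad}
The estimate \eqref{main_est} holds for every compact, $n$-AD-regular and uniformly non-planar set $E\subset\R^d$.
\end{theor}

Both theorems are particular cases of a statement about measures.

\begin{defin}
A probability measure $\mu$ on $\R^d$ is an \emph{$n$-cascade with constant $A$} if there are a rooted tree with generations $\mathcal W_0,\mathcal W_1,\dots$ and measures $\mu_\omega$, called \emph{pieces}, with the following properties. The piece at the root is $\mu$, each piece is the sum of its children, and for $\omega\in\mathcal W_j$:
\begin{enumerate}
\item $A^{-1}2^{-jn}\le\|\mu_\omega\|\le A2^{-jn}$ and $\diam(\supp\mu_\omega)\le A2^{-j}$;
\item for every unit vector $e$, the variance of $e\cdot x$ under $\mu_\omega/\|\mu_\omega\|$ is at least $A^{-1}4^{-j}$.
\end{enumerate}
\end{defin}

The pieces may overlap in any way, so $\mu$ need not have growth of degree $n$. The main result of the paper reads as follows.

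\begin{theor}\label{main_theorem}
If $E$ is the support of an $n$-cascade with constant $A$, then \eqref{main_est} holds with $C=C(d,A,\ve)$.
\end{theor}

By \cite{BV}, one cannot take $\ve=0$. We do not obtain the logarithmic loss that \cite{MU} gives for the four-corner set.

The proof has two parts. The first one concerns the directions in which the projection of $\mu$ is, up to an error $\ve$, injective and of locally constant density. We show that they have measure at most about $\ve$. To do so we look at the places where the height of the set over its projection jumps, and we follow them to finer angular scales, where the set of directions is denser. Propagation arguments for irregular sets of directions appear in the works of D\k{a}browski \cite{D1,D2}, although the mechanism here is different. The second part shows that, in the other directions, the local fluctuations of the projected density are not cancelled by the distant parts of $\mu$. So they accumulate and produce high density. The reduction of the problem to high densities goes back to \cite{PS} and \cite{NPV}, and our telescoping of entropies is in the spirit of \cite{HS}.

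\subsection*{The structure of the work}
\textit{Section \ref{s_prel}} fixes the notation and contains a Fourier estimate for cascades.

In \textit{Section \ref{s_main}} we state the Main Lemma and deduce Theorem \ref{main_theorem} from it.

\textit{Section \ref{s_key}} introduces the tiling defect and the Key Lemma, whose proof is completed in \textit{Section \ref{s_prop}}.

In \textit{Section \ref{s_stop}} we construct test functions through a stopping time argument. They are used in \textit{Section \ref{s_concl}} to prove the Main Lemma.

Finally, \textit{Section \ref{s_appl}} contains the proofs of Theorems \ref{thm_ss} and \ref{thm_ad}.

\section{Preliminaries and notation}\label{s_prel}
From now on $\mu$ is an $n$-cascade with support $E$. The constants $c,C$ and those implicit in $\lesssim$ and $\approx$ depend on $d$, on $A$ and on the small exponents that we fix. Lebesgue measure is denoted by $|\cdot|$. Dyadic cubes of generation $j$ have side length $\ell=2^{-j}$, and their boundaries form the \emph{grid} of generation $j$. In $\R^d$ we only consider cubes $R$ with $\mu(R)>0$, and we write $\mu_R=\mu|_R$. We round scales to powers of $2$ without comment.

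We split $\R^d=\R^n\times\R^{d-n}$ and write $x=(y_x,v_x)$. Let $T=[0,1)^D$, $D=n(d-n)$, regarded as a set of $n\times(d-n)$ matrices, and put
\[
\pi_tx=y_x+tv_x .
\]
Finitely many rotations of this chart cover $G(d,n)$, and rotations preserve cascades. Hence it suffices to estimate $\int_T|\pi_t(E(r))|\,dt$. We write $\pi_t\nu$ for the image of a measure $\nu$. The measure of a set $\mathcal F$ of pairs $(x,t)$ is $|\mathcal F|=(\mu\times dt)(\mathcal F)$.

The definition of cascade gives
\begin{equation}\label{lower}
\mu(B(x,r))\gtrsim r^n\qquad\text{for }x\in E,\ r\le1,
\end{equation}
so that $\sum_R\ell(R)^n\lesssim1$ in each generation. It also gives, for each hyperplane $L$,
\begin{equation}\label{diffuse}
\mu_\omega\{x:\dist(x,L)\ge c2^{-j}\}\ge c\|\mu_\omega\|\qquad\text{for }\omega\in\mathcal W_j .
\end{equation}
Each piece, once rescaled and normalized, is a cascade with constant $A^2$.

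\vspace{2mm}\noindent{\bf A Fourier estimate.}
The next lemma is a flattening estimate of the kind proved in \cite{Ts} and \cite{Kh}. We give a direct proof.

\begin{lemm}\label{fourier}
Let $\omega\in\mathcal W_j$, $r=2^{-j}$, $0\le\nu\le\mu_\omega$ and $L\ge1$. For all $t\in T$ outside a set of measure $CL^{-c}$ we have $|\widehat{\pi_t\nu}(\xi)|\lesssim L^{-c}r^n$ whenever $|\xi|\ge L/r$.
\end{lemm}
\begin{proof}
We may assume that $j=0$. Let $M=2^b$ be a large constant. Let $S$ be the sum of $M^2$ samples of $\mu$ minus the sum of $M^2$ more, all independent. Let $S_l$ be its conditional expectation given the pieces of generation $l$ from which the samples are drawn.

Given these pieces, $Z=(S_{l+b}-S_l)/(M2^{-l})$ is a sum of $2M^2$ independent centered vectors of length $\lesssim1/M$ and covariance $\gtrsim M^{-2}\mathrm{Id}$. Thus each moment of $Z$ is bounded uniformly in $M$, and its characteristic function is bounded by $e^{-c|\xi|^2}$ for $|\xi|\le cM$. Hence $\mathbb P(Z\in B(z,s))\lesssim s^d$ for $s\geq1/M$. For $q=d-1/4$ we infer that
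\[
\Ex\,(|z+Z|+1/M)^{-q}\le C(|z|+1)^{-q},
\]
with $C$ independent of $M$; for large $z$, use H\"older's inequality on $\{|Z|>|z|/2\}$. Iterating, $\Ex(|S_{ib}|+M2^{-ib})^{-q}\le C^i\le2^{ib/4}$ if $b$ is large. Since $|S-S_l|\lesssim M^22^{-l}$, we get $\mathbb P(|S|\le s)\lesssim s^{d-1/2}$.

The same bound holds with $\nu$ in place of $\mu$, so $\int_{|\zeta|\le X}|\hat\nu|^{2M^2}\lesssim X^{1/2}$ for $X\ge1$. As $\hat\nu$ is Lipschitz, for small $c$ the set $\{|\zeta|\approx X:|\hat\nu(\zeta)|\ge X^{-c}\}$ is covered by $CX^{3/4}$ unit balls. Now $\widehat{\pi_t\nu}(\xi)=\hat\nu(\xi,t^{\mathsf T}\xi)$, and the plane $\{(\xi,t^{\mathsf T}\xi)\}$ meets a given one of these balls for a set of $t$ of measure $\lesssim X^{-1}$. We conclude by summing over dyadic $X\gtrsim L$.
\end{proof}

\vspace{2mm}\noindent{\bf Smoothing and entropy.}
Let $Z_1,Z_2,\dots$ be independent and uniform in the unit ball of $\R^n$, and let $\phi$ be the density of $\sum_i2^{-i}Z_i$. It is smooth, radial, positive in the open unit ball and zero outside. With $\phi_s=s^{-n}\phi(\cdot/s)$, we have $\phi_{2s}=\Ex\,\phi_s(\cdot-sZ_1)$. We set
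\[
\nu_{t,s}=\phi_s*\pi_t\nu,\qquad \cE(\nu,t,s)=\int\Phi(\nu_{t,s})\,dy,\qquad\Phi(a)=(1+a)\log(1+a)-a .
\]
The function $q(a,b)=(a-b)^2/(1+a+b)$ is convex and Lipschitz on $[0,\infty)^2$. Since $\Phi''(a)=1/(1+a)$, for a random variable $a\geq0$ and for numbers $a_i\ge0$ with sum $\rho$ we have
\begin{equation}\label{jensen}
\Ex\Phi(a)-\Phi(\Ex a)\ge\tfrac12\Ex\, q(a,\Ex a),
\end{equation}
\begin{equation}\label{superadd}
\Phi(\rho)-\sum_i\Phi(a_i)\ge\frac{\rho}{2(1+\rho)}\big(\rho-\max_ia_i\big).
\end{equation}
So $\cE$ increases when $s$ is halved, and it is superadditive in $\nu$. Finally, if $\nu$ is supported in a cube of side $\ell$ which contains $x$, then
\begin{equation}\label{cont}
\big\|\nu_{t,s}-\nu_{t',s}(\cdot-(t-t')v_x)\big\|_1\lesssim|t-t'|\,\frac{\ell}{s}\,\|\nu\| .
\end{equation}
We write $\delta_zf(y)=f(y+z)-f(y)$.

\section{The Main Lemma}\label{s_main}
\begin{lemm}[Main Lemma]\label{main_lemma}
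Let $\eta>0$ and let $J$ be large enough, depending on $d$, $A$ and $\eta$. For every $\Lambda\ge1$,
\[
\big|\{(x,t):\pi_t\mu(B(\pi_tx,s))\le\Lambda s^n\text{ for all }s\ge2^{-J}\}\big|\le\Lambda J^{-1+\eta}.
\]
\end{lemm}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
Let $r=2^{-J_1}$ be small, and fix a point in the support of each piece of generation $J_1$. For each $t$, select a maximal family of these pieces whose points have $r$-separated projections, and let $\nu^t$ be their sum. Then $|\pi_t(E(r))|\lesssim\|\nu^t\|$, and $\pi_t\nu^t(B(y,s))\lesssim s^n$ for $s\ge r$. We have to bound $\mathsf F=\int_T\|\nu^t\|\,dt$, and we may assume $\mathsf F\ge1/J_1$.

For $\omega\in\mathcal W_j$, let $g_j(\omega,t)\in[0,1]$ be the selected fraction of $\mu_\omega$. This is a martingale in $j$ when $\omega$ has weight $\|\mu_\omega\|$. Integrating in $\omega$ and $t$, the quantity $\int g_j\log g_j$ increases in total by at most $\mathsf F\log(1/\mathsf F)$. Its increment from $j$ to $j+J$ is $\gtrsim\mathsf F^{-1}(\int|g_{j+J}-g_j|)^2$. So, for $J=\lfloor J_1/\log^2J_1\rfloor$, there is $j\le J_1-J$ with $\int|g_{j+J}-g_j|\le\mathsf F/4$. Call $(\omega,t)$ good if the mean of $|g_{j+J}-g_j|$ over the descendants of $\omega$ is at most $g_j/2$. The good pairs carry half of $\int g_j=\mathsf F$.

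For a good pair, let $\mu'$ be the sum of the descendants with $g_{j+J}\ge g_j/4$. Then $\|\mu'\|\ge\|\mu_\omega\|/3$, and $\pi_t\mu'(B(y,s))\lesssim s^n/g_j$ for $s\ge2^{-j-J}$. By Vitali's covering lemma, the points $x$ such that $\pi_t\mu_\omega(B(\pi_tx,s))>\Lambda s^n$ for some $s\ge2^{-j-J}$ have $\mu'$-measure $\lesssim\|\mu_\omega\|/(g_j\Lambda)$. This is less than $\|\mu_\omega\|/6$ if $\Lambda\geq C/g_j$. The Main Lemma, applied to the rescaled piece, now gives
\[
|\{t:(\omega,t)\text{ is good},\ g_j(\omega,t)\ge g\}|\lesssim J^{-1+\eta}/g,\qquad 0<g\le1.
\]
Integrating over $1/J\le g\le1$ we obtain $\mathsf F\lesssim J^{-1+\eta}\log J$.
\end{proof}

In the rest of the proof $J$ is large and $N=\log_2J$. We write $a\lessapprox b$ if $a\le2^{C\sqrt N}b$. We fix a multiple $H$ of $8$ with $C_1N\le H\le 2C_1N$, where $C_1=C_1(d,A)$ is large, and a multiple $W$ of $H$ with $W\approx2^{\sqrt N}$. Notice that $2^{-cW}$ is smaller than any fixed power of $1/J$.

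\section{The Key Lemma and a local model for almost tilings}\label{s_key}
For a function $g$ of dyadic cubes, let $\Ex_lg(R)$ be the $\mu$-weighted mean of $g$ over the subcubes of $R$ of side $2^{-l}\ell(R)$. We define
\[
h_k(R,t)=\frac{\cE(\mu_R,t,2^{-k}\ell(R))}{\mu(R)},\qquad\Gamma_k=h_{7k}-h_k,\qquad\Delta_k=\Gamma_k+(h_{7k}-\Ex_{3k}h_k).
\]
Both summands of the \emph{tiling defect} $\Delta_k$ are non-negative. A point $x\in R\cap E$ is \emph{interior} if $\dist(x,\partial R)\ge2^{-W/2}\ell(R)$. The cube $R$ is \emph{thin} if its other points have measure at most $\mu(R)/J$.

\begin{lemm}[Key Lemma]\label{key}
Let $\eta>0$ and let $J$ be large. Let $k$ be a multiple of $H$ with $W\le k\le2^{200\sqrt N}$, and let $R$ be a thin cube with $\ell(R)\le1$. For $\ve\ge1/J$, the set $G=\{t\in T:\Delta_k(R,t)\le\ve\}$ satisfies $|G|\le J^\eta\ve$.
\end{lemm}

We dilate by $1/\ell(R)$ and multiply $\mu$ by $\ell(R)^{-n}$. Then $\ell(R)=1$, while $\Delta_k$, \eqref{lower} and \eqref{diffuse} are unaffected. We fix $\sigma>0$ small in terms of $d,A,\eta$, and put
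\[
K_i=J^{\sigma^{20-3i}}\quad(0\le i\le4),\qquad\beta=1/K_4 .
\]

The next lemma says that, for $t\in G$, the measure $\mu_R$ is locally close to the lift of a multiple of Lebesgue measure to the graph of a function $V_t$.

\begin{lemm}\label{model}
For each $t\in G$ there are a function $\bar\rho_t$, constant on the dyadic cubes of $\R^n$ of generation $3k/2$, and a function $V_t\colon\R^n\to\{v_x:x\in R\}$, constant on those of generation $5k$, with the following properties. There is a set $\Irr\subset R\times G$ with
\begin{equation}\label{irr}
|\Irr|\lesssim\beta^{-3}\ve\,\mu(R)|G|
\end{equation}
such that every other pair $(x,t)\in R\times G$, which we call \emph{regular}, satisfies \textup{(a), (b), (c)} below. Here $\bar\rho=\bar\rho_t(\pi_tx)>0$, $2^{-6k}\le w\le8\cdot2^{-2k}$ and $B=B(\pi_tx,w)$.
\begin{itemize}
\item[(a)] $\bar\rho_t$ is constant on $B(\pi_tx,2^{-7k/4})$. The function $V_t$ is constant on $B(\pi_tx,2^{-21k/4})$, where $|V_t-v_x|\lesssim2^{-3k}$.
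\item[(b)] If $|f(y,v)|\le1$ and $f$ is $2^{13k/2}$-Lipschitz in $y$ and $2^{5k/2}$-Lipschitz in $v$, then
\[
\Big|\int_{\pi_t^{-1}B}f(\pi_tx',v_{x'})\,d\mu_R(x')-\bar\rho\int_Bf(y,V_t(y))\,dy\Big|\lesssim\beta\bar\rho w^n .
\]
Moreover $\int_B|(\mu_R)_{t,2^{-7k}}-\bar\rho|\lesssim\beta\bar\rho w^n$.
\item[(c)] Say that a ball $B'$ of radius $r$ is \emph{curved} if, for every affine map $\mathsf a$,
\[
\big|\{y\in B':|V_t-\mathsf a|\ge c(1+|\nabla\mathsf a|)r-C2^{-3k}\}\big|\ge c|B'| .
\]
Then $B$ is curved. In any boundedly overlapping family of balls $B'\subset B$ of radius at least $2^{-6k}$, those which are not curved have total volume $\lesssim\beta w^n$. The constants in the definition do not depend on $\sigma$.
\end{itemize}
\end{lemm}
\begin{proof}
Fix $t$. Let $Q$ range over the subcubes of $R$ of side $2^{-3k}$. Put $\rho^Q=(\mu_Q)_{t,2^{-7k}}$ and $\rho=\sum_Q\rho^Q$. We couple $x$ with $y$ through the measure $\phi_{2^{-7k}}(y-\pi_tx)\,d\mu_R(x)\,dy$, whose second marginal is $\rho\,dy$.

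Write $\phi_{2^{-k}}=\kappa*\phi_{2^{-7k}}$, with $\kappa$ a symmetric probability. By \eqref{jensen} and the convexity of $q$, we have $\int q(\rho,\kappa*\kappa*\rho)\le2\ve\mu(R)$. Let $\bar\rho_t$ be the average of $\kappa*\kappa*\rho$ on the cubes of generation $3k/2$. Averaging changes this function by $O(2^{-k/2}\mu(R))$ in $L^1$. We treat each $\rho^Q$ in the same way, starting from the width $2^{-4k}$, and get functions $b^Q$ constant on the cubes of generation $5k$. The definition of $\Delta_k$ and \eqref{superadd} give
\begin{equation}\label{three}
\int q(\rho,\bar\rho_t)+\sum_Q\int q(\rho^Q,b^Q)+\int\frac{\rho}{1+\rho}\big(\rho-\max_Q\rho^Q\big)\lesssim\ve\mu(R).
\end{equation}
By \eqref{lower}, $\bar\rho_t\ge c_0>0$ within distance $2^{-k}/10$ of the projection of any interior point. Let $Q(y)$ maximize $b^Q(y)$, and let $V_t(y)$ be the $v$-coordinate of its center.

Let $e$ be the measure on $\{\bar\rho_t\ge c_0\}$ with density
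\[
(\rho+\bar\rho_t)\mathbf 1_{\{|\rho-\bar\rho_t|>\beta\bar\rho_t\}}+\big(\rho-\rho^{Q(y)}\big)+\rho',
\]
where $\rho'$ is the part of $\rho$ due to non-interior points. We claim that $\|e\|\lesssim\beta^{-2}\ve\mu(R)$. Only the middle term needs comment, and only where $\rho\ge c_0/2$. If $\max_Q\rho^Q<3\rho/4$, or if this maximum is attained at $Q(y)$, we use the last integral in \eqref{three}. Otherwise $|\rho^Q-b^Q|\ge\rho/4$ for $Q(y)$ or for the maximizing cube, and we use the second term.

Declare $(x,t)$ regular if
\begin{itemize}
\item $x$ is interior and $x\in Q(\pi_tx)$;
\item the two balls in (a) miss the grids of generations $3k/2$ and $5k$, respectively;
\item $e(B(\pi_tx,w))\le\beta\bar\rho w^n$ for $2^{-6k}\le w\le16\cdot2^{-2k}$.
\end{itemize}
The relevant neighborhoods of the grids have relative volume $\lesssim2^{-k/4}$ in each cube of generation $3k/2$. So the first two conditions fail on a set of measure $\lesssim\|e\|+\mu(R)/J$. By Vitali's lemma and the bound $\rho\,dy\le2\bar\rho_t\,dy+e$, the last one fails on a further set of measure $\lesssim\|e\|/\beta$. This proves \eqref{irr} and (a).

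To obtain (b), replace successively $\pi_tx'$ by the coupled point $y$, then $v_{x'}$ by $V_t(y)$, and then $\rho$ by $\bar\rho$.

For (c), it suffices to show that $B'$ is curved when $e(B')\le c_1\bar\rho r^n$, with $c_1$ small. For a suitable coordinate $l$, the affine function $x'\mapsto(v_{x'}-\mathsf a(\pi_tx'))_l$ has gradient of size $\approx1+|\nabla\mathsf a|$. Take the pieces of a generation with diameter about $cr$ whose supports contain an interior point over $\frac12B'$. They lie in $R$, project into $\frac34B'$, and have total mass $\gtrsim\bar\rho r^n$. Apply \eqref{diffuse} to each of them and pass to the coupled points $y$, which loses mass at most $e(B')$.
\end{proof}

For a regular pair we put
\[
F(x,t;w,u)=\frac1{|B(0,w)|}\int_{B(\pi_tx,w)}\min\Big(\frac{|V_t(y)-v_x|}{u},1\Big)\,dy .
\]
Let $\alpha=\alpha(d,A)\le2^{-n-3}$ be a small constant.

\begin{defin}[Unresolved pairs]
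Let $w\le u$. We denote by $\cB(w,u)$ the set of pairs in $R\times G$ which belong to $\Irr$ or satisfy $F(x,t;w,u)\ge\alpha$. We denote by $\cB(w,u,\gamma)$ the set of $(x,t)\in\cB(w,u)$ such that $\{t':(x,t')\in\cB(w,u)\}$ has density at least $\gamma$ in the largest dyadic cube of side at most $w/u$ containing $t$.
\end{defin}

\begin{lemm}[Propagation]\label{step}
Let $w\le\min(u,2^{-2k})$ and $u\ge2^{-9k/4}$, and suppose that $|\cB(w,u,\gamma)|>\beta^{-2}|\Irr|$. Then there are $u'\ge u/J$, $w'\le\min(w,u')$ and $K'\ge K_0^{1/2}$ such that
\[
|\cB(w',u',K'\gamma)|\ge(K')^{-1-10\sigma}|\cB(w,u,\gamma)| .
\]
\end{lemm}

\begin{proof}[Proof of the Key Lemma]
We may assume $|G|\ge1/J$. Take $w=u=2^{-2k}$. By (c) with $\mathsf a\equiv v_x$, we have $\cB(w,u,|G|)=R\times G$ if $\alpha$ is small. Apply Lemma \ref{step} as long as possible. Densities do not exceed $1$, so the product of the factors $K'$ is at most $1/|G|$. Hence there are at most $C(\sigma)$ steps, and $u$ stays above $2^{-9k/4}$. When the process stops,
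\[
|G|^{1+10\sigma}\mu(R)|G|\le\beta^{-2}|\Irr|\lesssim\beta^{-5}\ve\,\mu(R)|G| .
\]
Thus $|G|\le J^{11\sigma}\ve$.
\end{proof}

\section{The propagation of unresolved pairs}\label{s_prop}
In this section we prove Lemma \ref{step}. Write $\cB=\cB(w,u,\gamma)$.

\subsection{A dichotomy}
Fix a regular pair $(x,t)\in\cB$. We use coordinates centered at $x$, so that $\pi_{t'}x=0$ for all $t'$, and $V$ stands for $V_t(\pi_tx+\cdot)-v_x$.

Along the widths $2^{-i}w$, the quantity $F$ falls from at least $\alpha$ to at most $2^{-k/2}$ in $O(k)$ steps, by (a). So one of these widths, which we rename $w$, satisfies
\[
F(x,t;w/2,u)<\alpha,\qquad F(x,t;w,u)-F(x,t;w/2,u)\gtrsim1/k .
\]
In particular $w\ge2^{-21k/4}$. Let $\widetilde V$ be the projection of $V$ onto any ball centered at $0$ of radius at least $u$. The second inequality bounds the mean oscillation of $\widetilde V$ on $B(0,w)$ from below by $cu/k$. The first one says that $|V|\le u$ on a fixed portion of that ball. Therefore, for every ball with $B(0,w)\subset B\subset B(0,2w)$,
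\begin{equation}\label{osc}
\inf_{v}\int_B|\widetilde V-v|\gtrapprox\int_B|\widetilde V|\gtrapprox uw^n .
\end{equation}

Let $\theta=k^{-3}$. There are balls $B_1\subset B_2\subset B_3$ centered at $0$, whose radii are consecutive multiples of $\theta w$ in $[w,2w]$, such that
\[
F_b(\lambda):=w^{-n}\int_{B_b}\min(|V|/\lambda,1)\,dy\quad\text{satisfies}\quad F_3(\lambda)\le2F_1(\lambda)
\]
for all dyadic $\lambda\in[u,J]$. Indeed, there are $O(k)$ values of $\lambda$, and by \eqref{osc} each integral can double only $O(k)$ times as the radius grows. Put
\[
\Theta(\lambda)=w^{-n}|\{y\in B_2:|V(y)|>\lambda\}| .
\]
Let $U$ be the least dyadic number with $F_2(U)\le1/K_0$. Then $K_0u\lessapprox U\lesssim K_0$. We say that the pair has a \emph{heavy tail} if $\Theta(\lambda_0)\ge F_2(\lambda_0)^{1+\sigma}$ for some dyadic $\lambda_0\in[U,K_3^2U]$. Otherwise it has a \emph{light tail}.

In each case we shall attach a few more dyadic parameters to the pair. One of them is a scale $h$, smaller than the original $w/u$. All the parameters together, including $w$, $U$ and the three radii, take $k^{O(1)}$ values. So we can find $\mathcal F\subset\cB\setminus\Irr$ with $|\mathcal F|\gtrapprox|\cB|$ on which the case and the parameters are constant. A \emph{slice} is a non-empty set
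\[
S=\{t\in I:(x,t)\in\mathcal F\},\qquad I\text{ a dyadic cube of side }h .
\]
The slices of density less than $\gamma|\mathcal F|/(2|\cB|)$ account for at most half of $\mathcal F$, by the definition of $\cB$. We discard them, so that $|S|\gtrapprox\gamma|I|$ for every slice.

We need two further remarks. First, suppose that $t,t'\in S$, that $h\lambda\le w$, and that $F_3(\lambda)\lesssim1/K$ for both $t$ and $t'$, where $K_0\le K\le1/\beta$. Testing (b) with a bump function adapted to $B_1$ gives
\begin{equation}\label{same}
\bar\rho_{t'}(0)=(1+O(1/K))\,\bar\rho_t(0).
\end{equation}
Second, any finite measure $\nu$ on $\R^n$ satisfies $\int_{B(y',r)}\nu(B(y,r))^{-1}d\nu(y)\lesssim1$. By (b), for every set $\mathcal X\subset R\times G$ this yields
\begin{equation}\label{transport}
\int_{\mathcal F}\frac{\mu\{x':(x',t)\in\mathcal X,\ |\pi_t(x'-x)|<3w\}}{\bar\rho_t(\pi_tx)\,w^n}\,d\mu(x)\,dt\lesssim|\mathcal X| .
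\end{equation}

\subsection{Heavy tails}
Let $K\approx1/F_2(\lambda_0)$, so that $K_0\le K\lesssim K_0K_3^2$. There is a dyadic $\lambda\ge\lambda_0$ with
\begin{equation}\label{dust}
\Theta(\lambda)-\Theta(2\lambda)\gtrapprox K^{-1-\sigma},\qquad F_3(\lambda)\lesssim1/K .
\end{equation}
We take $h=c\,\theta w/\lambda$, with $c$ small. Fix a slice $S\subset I$ and $t_0\in S$, and write $\bar\rho=\bar\rho_{t_0}(0)$. By (b), the points $x'\in R$ with
\begin{equation}\label{fast}
\pi_{t_0}x'\in B_2,\qquad\lambda/2\le|v_{x'}|\le4\lambda
\end{equation}
have mass $\gtrapprox K^{-1-\sigma}\bar\rho w^n$. As $t$ varies, their projections move across those of the bulk of the measure. We show that they can seldom avoid them. Below, $C_*$ is a large dimensional constant and $h_{\min}=2^{-11k/2}/\lambda$.

\begin{lemm}\label{crossing}
Let $x'$ satisfy \eqref{fast}, let $h'\in[h_{\min},h]$ be dyadic, and let
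\[
Z=\{t\in S:(x',t)\notin\cB(C_*\lambda h',\lambda/4)\}.
\]
Then the $h'$-neighborhood of $Z$ has measure $\lessapprox|I|/K$.
\end{lemm}
\begin{proof}
Assume $Z\neq\emptyset$. Let $\mu_0$ be the restriction of $\mu_R$ to $\{|v|\le\lambda/8\}$. For a compactly supported Lipschitz function $\varphi$ on $\R^D$, consider the image of $\varphi\,dt$ under $t\mapsto\pi_t(x''-x')$. Evaluate its density at $0$ and integrate in $d\mu_0(x'')$. This defines a linear functional $L(\varphi)$. For any $t_1$ we have
\[
L(\varphi)=\int g_\varphi\big(\pi_{t_1}(x''-x'),v_{x'}-v_{x''}\big)\,d\mu_0(x''),
\]
where $g_\varphi(\cdot,v)$ is the density of the image of $\varphi\,dt$ under $t\mapsto(t-t_1)v$.

Call $\varphi$ a bump of size $s\in[h',h]$ if $0\le\varphi\le1$, $\varphi$ is $C/s$-Lipschitz, and $\supp\varphi\subset B(t_1,Cs)$ for some $t_1\in Z$. Put $M=s^D(\lambda s)^{-n}$. For $|v|\approx\lambda$, the function $g_\varphi(\cdot,v)$ is supported in $B(0,C_*\lambda s)$ and has integral $\int\varphi$. Moreover
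\[
0\le g_\varphi\lesssim M,\qquad|\nabla_yg_\varphi|\lesssim M/(\lambda s),\qquad|\nabla_vg_\varphi|\lesssim M/\lambda .
\]
Let $\mathrm{Err}(\varphi)$ be the size of the error made by replacing $v_{x'}-v_{x''}$ with $v_{x'}$. In a boundedly overlapping family of bumps of size $s$, a given $x''$ contributes to $\lesssim(h/s)^{D-n}$ of these errors, and only if $\pi_{t_0}x''\in B_3$. So, by (b) and \eqref{dust},
\[
\sum_\varphi\mathrm{Err}(\varphi)\lesssim\frac{h^D}{(\lambda h)^n}\int_{\pi_{t_0}^{-1}B_3}\frac{|v_{x''}|}{\lambda}\,d\mu_0\lessapprox\frac{\bar\rho\,|I|}{K}.
\]
After the replacement we bound $\mu_0$ by $\mu_R$. Then (b) at the regular pair $(x',t_1)$, together with (a) and \eqref{same}, gives
\begin{equation}\label{up}
L(\varphi)\le\bar\rho\int\varphi+C\bar\rho s^D/K+\mathrm{Err}(\varphi).
\end{equation}
If $s=h'$, then (b) and the definition of $Z$ give the better bound
\begin{equation}\label{up2}
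L(\varphi)\le C\alpha\bar\rho\,(h')^D .
\end{equation}
If $s=h$, we use (b) at $(x,t_0)$. Since $\mu_R-\mu_0$ has mass $\lesssim\bar\rho w^n/K$ over $B_3$, we get
\begin{equation}\label{down}
\Big|L(\varphi)-\bar\rho\int\varphi\Big|\lessapprox\bar\rho\,|I|/K .
\end{equation}

Let $\chi_s=\min(1,(2-\dist(\cdot,Z)/s)_+)$, and write
\[
\chi_h=\chi_{h'}+\sum_{h'\le s<h}(\chi_{2s}-\chi_s),
\]
with $O(k)$ dyadic terms. A Lipschitz partition of unity splits each term on the right into bumps. Apply \eqref{down} to $\chi_h$, \eqref{up2} to the bumps of $\chi_{h'}$, and \eqref{up} to all the others. We obtain $(1-C\alpha)\int\chi_{h'}\lessapprox|I|/K$, and $C\alpha\le1/2$.
\end{proof}

Let $\gamma_S=|S|/|I|$. Cover $S$ by the maximal dyadic cubes $I'\subset I$ in which $S$ has density at least $K^{1-\sigma}\gamma_S$, or whose side is $h_{\min}$. In each of them the density is at most $2^DK^{1-\sigma}\gamma_S$. By Lemma \ref{crossing}, the cubes of side $h'$ which meet the corresponding set $Z$ contain a portion $\lessapprox K^{-\sigma}$ of $S$. There are $O(k)$ values of $h'$, so the remaining cubes contain half of $S$.

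If $I'$ is a remaining cube, then $\{x'\}\times(S\cap I')\subset\cB(C_*\lambda h',\lambda/4)$. For $h'=h_{\min}$ the latter set equals $\Irr$, by (a). Thus, for each $x'$ as in \eqref{fast} and for half of the $t\in S$, the pair $(x',t)$ belongs to
\[
\mathcal X=\Irr\cup\bigcup_{h'}\cB\big(C_*\lambda h',\lambda/4,K^{1-2\sigma}\gamma\big).
\]
By \eqref{transport}, $|\mathcal X|\gtrapprox K^{-1-\sigma}|\cB|$. This is much larger than $|\Irr|$. So one of the sets in the union has measure at least $K^{-1-2\sigma}|\cB|$, which proves Lemma \ref{step} with $K'=K^{1-2\sigma}$.

\subsection{Light tails}
We have $2\lambda F_2(2\lambda)\le\lambda F_2(\lambda)+\lambda\Theta(\lambda)\le(1+K_0^{-\sigma})\lambda F_2(\lambda)$ for the $O(N)$ dyadic values of $\lambda$ in $[U,K_3^2U]$. Hence $\lambda F_2(\lambda)\le2U/K_0$ in this range, and
\begin{equation}\label{tail}
\Theta(\lambda)\lesssim(U/\lambda)^{1+\sigma}\qquad\text{for }U\le\lambda\le K_3^2U .
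\end{equation}
Let $\widetilde V$ be the projection of $V$ onto $\bar B(0,K_3U)$, and put $r_0=\theta w/100$.

\begin{lemm}\label{wiggle}
There are dyadic numbers $s\in[2^{-11k/2},r_0]$ and $K\in[K_1^{3/\sigma},2K_2K_3]$ with the following properties.
\begin{enumerate}
\item There is a function $\Psi$ supported in $B_2$, with $\int\Psi=0$ and $|\nabla^a\Psi|\lesssim s^{-a}$ for $0\le a\le2$, such that $\big|\int\nabla\Psi\otimes\widetilde V\big|\ge K_0^{-4}Uw^n/s$.
\item Let $r=s/K_2$ and $u'=KU/K_2$. There is a set $Y\subset B_2$ with $|Y|\ge K^{-1-\sigma}w^n$ such that every $y\in Y$ has $|V(y)|\le K_3^2U$, and the mean of $\min(|V-V(y)|/u',1)$ over $B(y,2r)$ is at least $2^{-n-1}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Norms are taken with respect to $w^{-n}dy$, and $B^b$ is the $b$-neighborhood of $B_1$. Let $\Omega_1(r,b)$ and $\Omega_2(r,b)$ be the $L^p$ norms of $\delta_z\widetilde V(y)$ and of $\widetilde V(y+z)-2\widetilde V(y)+\widetilde V(y-z)$, for $y\in B^b$ and $z$ uniform in $B(0,r)$. We claim that, for $p\in\{1,1+\sigma/2\}$, $2^{-6k}\le r\le r_0$ and $b\le10r_0$,
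\begin{equation}\label{moduli}
\Omega_1(2r,b)\le C\,\Omega_2(r,b+4r)+CK_3^{-\sigma/4}U,
\end{equation}
with $C$ independent of $\sigma$.

Cover $B^b$ by balls of radius $r$ with bounded overlap, and let $B'$ denote their triples. Discard those $B'$ which are not curved, or on a small fixed portion of which $\widetilde V\ne V$. By (c) and \eqref{tail} they have total volume $\lesssim K_3^{-1-\sigma}w^n$, and they account for the last term in \eqref{moduli}. On any other ball, curvedness controls the slope of the best affine approximation. So
\begin{align*}
\inf_v\int_{B'}|\widetilde V-v|^p&\lesssim\inf_{\mathsf a}\int_{B'}|\widetilde V-\mathsf a|^p+2^{-3kp}|B'|\\
&\lesssim\int_{B'}\big(|\widetilde V-\phi_r*\widetilde V|^p+|r^2\nabla^2\phi_r*\widetilde V|^p+2^{-3kp}\big).
\end{align*}
As $\phi$ is even, the first two integrands are bounded by averages of second differences. This proves \eqref{moduli}.

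Take first $p=1$ and $r=r_0/K_0^2$. The minimality of $U$ gives $\|\widetilde V\|_{L^1(B_1)}\gtrsim U/K_0$. By \eqref{osc} and Poincar\'e's inequality for $\phi_r*\widetilde V$, we get $\Omega_1(2r,0)\gtrapprox K_0^{-3}U$. On the other hand, $\phi_{r_0}*\widetilde V$ contributes $O(K_0^{-4}U)$ to $\Omega_2(r,4r)$, by \eqref{tail}. Thus \eqref{moduli} implies
\[
\|\widetilde V-\phi_{r_0}*\widetilde V\|_{L^1(B^{r_0})}\gtrapprox K_0^{-3}U .
\]
Let $s_1=2^{-11k/2}$. Since $V$ is constant on the cubes of generation $5k$ and $w\ge2^{-21k/4}$, we may replace the first $\widetilde V$ by $\phi_{s_1}*\widetilde V$ at the cost $O(2^{-k/4}K_3U)$. Now $\partial_s\phi_s=-\sum_i\partial_i\psi^i_s$, where $\psi^i(y)=y_i\phi(y)$ has mean zero. So there are $s'\in[s_1,r_0]$ and indices $i,l$ with
\begin{equation}\label{lp}
\|s'\partial_i\psi^i_{s'}*\widetilde V_l\|_{L^1(B^{r_0})}\ge K_0^{-4}U .
\end{equation}
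Let $s\in[s',2s')$ be dyadic. Restrict the sign of the function in \eqref{lp} to $B^{r_0}$, and let $\Psi$ be its convolution with $\psi^i_{s'}$. This gives (1).

Take now $p=1+\sigma/2$. Recall from \cite{BCL} that, for $1<p\le2$,
\[
\|f+g\|_p^2+(p-1)\|f-g\|_p^2\le2\|f\|_p^2+2\|g\|_p^2 .
\]
Applied to two consecutive differences of $\widetilde V$, this yields
\[
\Omega_1(2r,b)^2+\tfrac\sigma2\,\Omega_2(r,b+4r)^2\le4\,\Omega_1(r,b+4r)^2 .
\]
By \eqref{moduli}, we have $2\Omega_1(r,b+4r)\ge(1+c\sigma)\Omega_1(2r,b)$ as long as $\Omega_1(2r,b)\ge K_2^{-2}U$. By \eqref{lp} we can start from $\Omega_1(s,r_0)\gtrsim K_0^{-4}U$. At $r=s/K_2$ we reach
\[
\Omega_1(r,5r_0)\ge K_2^{-1+c\sigma}U,
\]
with $c$ independent of $\sigma$. Hence there is a dyadic $u'=KU/K_2\le2K_3U$ such that the pairs $(y,z)$ with $|\delta_z\widetilde V(y)|>u'$ have normalized measure at least $K_2^{c\sigma/2}K^{-p}$. This measure is $O(1)$, so $K\ge K_1^{3/\sigma}$ if $\sigma$ is small.

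For such a pair, the triangle inequality on $B(y,r)$ shows that $y$ or $y+z$ satisfies the bound on the mean in (2). Finally, by \eqref{tail}, removing the points with $|V|>K_3^2U$ costs only $O(K_3^{-2}w^n)$.
\end{proof}

We add $s$ and $K$ to the parameters and take $h=s/(K_1^3U)$. Let $h'=c_2r/u'=c_2s/(KU)$, with $c_2$ small. Fix a slice $S\subset I$ and $t_0\in S$, with its function $\Psi$ and with $\bar\rho=\bar\rho_{t_0}(0)$. Notice that \eqref{same} holds on $S$ with $K_0$ in place of $K$.

\begin{lemm}\label{cusp}
$S$ can be covered by $C(h/h')^{D-1}$ dyadic cubes of side $h'$.
\end{lemm}
\begin{proof}
Let $\chi(v)$ be a Lipschitz cut-off which equals $1$ for $|v|\le K_1U$ and $0$ for $|v|\ge2K_1U$. Split
\[
f(t)=\int\Psi(\pi_tx')\,d\mu_R(x')=f_1(t)+f_2(t)
\]
by inserting $\chi(v_{x'})$ and $1-\chi(v_{x'})$. By (b), $|f|\lesssim\beta\bar\rho w^n$ on $S$. By (b), \eqref{tail} and Lemma \ref{wiggle}, the gradient $\mathsf M=\nabla f_1(t_0)$ satisfies $|\mathsf M|\gtrsim K_0^{-4}\bar\rho w^nU/s$. On $I$ we have $|\nabla^2f_1|\lesssim\bar\rho w^n(K_1U/s)^2$, and so $|\nabla f_1-\mathsf M|\lesssim K_1^{-1}\bar\rho w^nU/s$.

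Let $t,t'\in S$ with $\tau=|t-t'|\ge h'$. The increment of $\Psi(\pi_tx')$ is $\lesssim\min(1,\tau|v_{x'}|/s)$, and it vanishes unless $\pi_tx'$ or $\pi_{t'}x'$ lies in $B_2$. Since $K_1U\lesssim s/\tau\le K_3^2U$, we may use (b) and \eqref{tail} for both $t$ and $t'$ to get
\[
|f_2(t)-f_2(t')|\lesssim\big(K_1^{-\sigma}\tau U/s+\beta\big)\bar\rho w^n .
\]
Also $\tau U/s\gtrsim1/K$, so the terms with $\beta$ are irrelevant. It follows that $|\mathsf M\cdot(t-t')|\le\frac12|\mathsf M|\,|t-t'|$. Thus an $h'$-separated subset of $S$ has an $h'/2$-separated projection onto $\mathsf M^\perp$.
\end{proof}

Consequently, half of $S$ lies in cubes $I'$ of side $h'$ in which its density is $\gtrapprox\gamma K/K_1^3\ge\gamma K^{1-\sigma}$. Fix $t\in S\cap I'$, with its set $Y$. By the last assertion of (b), the points $x'$ with $\dist(\pi_tx',Y)\le2^{-7k}$ have mass $\gtrsim K^{-1-\sigma}\bar\rho w^n$. If $(x',t)$ is regular, then (a) gives
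\[
F(x',t;2r,u')\ge2^{-n-2},\qquad|v_{x'}|\le2K_3^2U .
\]
We claim that, in this case, $(x',t')\in\cB(2r,u')$ for all $t'\in S\cap I'$. We may assume that $(x',t')$ is regular. By (a), (b) and \eqref{same}, the quantity $1-F(x',t';2r,u')$ equals
\[
\frac1{\bar\rho\,|B(0,2r)|}\int_{|\pi_{t'}(x''-x')|<2r}\Big(1-\frac{|v_{x''}-v_{x'}|}{u'}\Big)_+d\mu_R(x'')+O(1/K_0).
\]
When $t'$ is replaced by $t$, the relevant points $\pi_{t'}(x''-x')$ move by $O(c_2r)$. By (b), the first term changes by $O(c_2)$. The claim follows if $c_2$ is small.

Hence \eqref{transport} applies to $\mathcal X=\Irr\cup\cB(2r,u',K^{1-2\sigma}\gamma)$ and gives $|\mathcal X|\gtrapprox K^{-1-\sigma}|\cB|$. As before, Lemma \ref{step} follows with $K'=K^{1-2\sigma}$. This completes the proof of the Key Lemma.

\section{The stopping time conditions and the test functions}\label{s_stop}
We turn to the Main Lemma. Call a pair $(x,t)$ \emph{generic} if, for all $j\le J$, the point $\pi_tx$ is at distance at least $J^{-20}2^{-j}$ from the grid of generation $j$. After a random translation of $\mu$ we may assume that the non-generic pairs have measure at most $J^{-18}$, and that
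\begin{equation}\label{grid}
\mu\{x:x\text{ is within }b2^{-j}\text{ of the grid of generation }j\}\le J^2b
\end{equation}
for all $j\le J$ and $b\in\{2^{1-H/2},2^{-W/2}\}$. An error is \emph{negligible} if it is $O(J^{-3})$ after all summations and integrations.

\vspace{2mm}\noindent{\bf Stopping at high density.}
For each $t$, stop at the maximal dyadic cubes $Y\subset\R^n$ with $\ell(Y)\le1$ and $\pi_t\mu(Y)>\Lambda|Y|$. Let $\cA_j=\cA_j(t)$ be the complement of the stopped cubes of generation at most $j$, and set
\[
\pp_j=\int_T\pi_t\mu(\cA_j)\,dt .
\]
It suffices to prove that $\pp_J\le\Lambda J^{-1+4\eta}$. So we assume $\Lambda\le J$ and $\pp_J\ge1/J$.

Let $J'=\lfloor J/(3N^2)\rfloor$. There is $j_0\le J-3J'$ with $\pp_{j_0+3J'}\ge(1-1/N)\pp_{j_0}$. We put $\pp=\pp_{j_0}$. A cube $R\subset\R^d$ of generation $j$ is \emph{deep} if the $C_02^{-j}$-neighborhood of $\pi_tR$ lies in $\cA_j$, where $C_0$ is a large constant. Let $\cA_j^\circ$ be the set of points at distance more than $C_0^22^{-j}$ from the complement of $\cA_j$. The stopped cubes of generation $l$ have total volume at most $(\pp_{l-1}-\pp_l)/\Lambda$, after integration in $t$. Each of them contributes $O(2^{l-j})$ times its volume to $\cA_j\setminus\cA_j^\circ$. Therefore
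\begin{equation}\label{margin}
\sum_{j=j_0+J'}^{j_0+3J'}\int_T\Big(\Lambda|\cA_j\setminus\cA_j^\circ|+\pi_t\mu(\cA_j\setminus\cA_j^\circ)\Big)dt\lesssim\pp/N .
\end{equation}

\vspace{2mm}\noindent{\bf The choice of the depth.}
For $0\le i\le30\sqrt N$, let $k_i=10^iW$, and let $\cJ_i$ be the set of multiples of $H$ in $[j_0+J'+iJ'/N,\ j_0+2J']$. If $R_j(x)$ is the cube of generation $j$ containing $x$, put
\[
\Sigma_i(x,t)=1+\sum_{j\in\cJ_i}\Delta_{k_i}(R_j(x),t).
\]
By \eqref{margin}, on a set of pairs of measure at least $\pp/2$ all the cubes $R_j(x)$, $j\in\cJ_0$, are deep. There $1\le\Sigma_i\le J^2$, and so $\Sigma_{i+1}\ge W^{-1/10}\Sigma_i$ for some $i$. By pigeonholing we find $i$, a number $a\ge1$ and a subset $\mathcal C$ of these pairs such that
\begin{equation}\label{plateau}
|\mathcal C|\gtrsim\pp/N^2,\qquad\Sigma_i\le a\quad\text{and}\quad\Sigma_{i+1}\ge W^{-1/10}a/2\quad\text{on }\mathcal C .
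\end{equation}
We write $k=k_i$ and $\cJ=\cJ_{i+1}$. Let $\mathcal O\supset\mathcal C$ be the set of pairs with
\[
\sum_{j\in\cJ_i\setminus\cJ}\Delta_k(R_j(x),t)\le3a .
\]
This sum has $\gtrapprox J$ terms, so half of them are $\lessapprox a/J$. Cubes which are not thin have negligible mass, by \eqref{grid}. Thus the Key Lemma gives
\begin{equation}\label{O}
|\mathcal O|\le aJ^{-1+2\eta}.
\end{equation}
If $a\le J^\eta\Lambda$, then \eqref{plateau} and \eqref{O} finish the proof. So we assume
\begin{equation}\label{abig}
a>J^\eta\Lambda .
\end{equation}

Let $\bar t$ be the center of the dyadic cube of side $2^{-8k}$ containing $t$. A cube $R$ with generation in $\cJ$ is \emph{selected} at $t$ if the cubes $R'\supset R$ with generation in $\cJ_i$ satisfy
\[
\mu(R')\le J^2\ell(R')^n\qquad\text{and}\qquad\sum_{R'}\Delta_k(R',\bar t)\le2a .
\]
By \eqref{cont}, replacing $\bar t$ with $t$ changes each $\Delta_k(R',\cdot)$ by at most $2^{-k/2}$. So $R\times\{t\}\subset\mathcal O$ if $R$ is selected. Conversely, for $(x,t)\in\mathcal C$ all the cubes $R_j(x)$, $j\in\cJ$, are selected.

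From now on the cubes $R$ have generation in $\cJ$. The \emph{children} $P$ of $R$ are its subcubes of side $2^{-H}\ell(R)$. We use the following telescoping estimate. Let $\mathcal T$ be a union of trees with disjoint roots, let $g\geq0$ be $\lessapprox1$ on $\mathcal T$, and let $l\lessapprox1$ be a multiple of $H$. Then
\begin{equation}\label{tele}
\sum_{R\in\mathcal T}\mu(R)\,(g-\Ex_lg)(R)\lessapprox\sum_{R\text{ root}}\mu(R).
\end{equation}

\vspace{2mm}\noindent{\bf A decomposition of the measure.}
The overlap of the children of $R$ at depth $l$ is $o_l=h_l-\Ex_Hh_{l-H}\ge0$. With sums over multiples of $H$,
\[
\sum_{k<l\le7k}o_l=\Gamma_k+g-\Ex_Hg,\qquad\text{where }g=\sum_{k\le l<7k}h_l .
\]
Apply \eqref{tele} to the selected cubes contained in some deep cube. The roots lie over $\cA_{j_0}$, and the sum of $\Gamma_k\le\Delta_k$ along each branch is at most $3a$. Hence there is $k_*\in(k,7k]$ with
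\begin{equation}\label{overlap}
\int_T\sum_{R\text{ deep, selected}}\mu(R)\,o_{k_*}(R,t)\,dt\lesssim\frac Hk\,a\pp .
\end{equation}

Let $R$ be selected and let $\ell=\ell(R)$. A child $P$, with center $x_P$, is \emph{admissible} if $\dist(P,\partial R)\ge2^{-H/2}\ell$ and
\begin{equation}\label{growth}
\mu(B(x_P,u))\le J^{22n}u^n\qquad\text{for all }u\ge\ell(P).
\end{equation}
Partition $\R^n$ into cubes $Y$ of diameter $2^{-k_*}\ell/10$. We place them so that the shrunken cubes $Y'=(1-2^{-k/2})Y$ carry all but $O(2^{-k/2})$ of $\pi_{\bar t}\mu_R$. Assign each $Y$ to a child $P$ which maximizes $\pi_{\bar t}\mu_P(Y)$. If $P$ is admissible, let $\nu_P$ be the part of $\mu_P$ that $\pi_{\bar t}$ maps into the cubes $Y'$ assigned to $P$. Otherwise let $\nu_P=0$. We write
\[
\mu_R=\sum_P\nu_P+\tau_R .
\]
This decomposition depends on $t$ only through $\bar t$. For different $P$, the measures $\pi_t\nu_P$ have supports at mutual distance $\gtrsim2^{-15k/2}\ell$.

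If $R$ is deep and of generation $j$, call $x\in R$ \emph{lost} if $(x,t)$ is not generic, or if $\pi_tx\notin\cA_l^\circ$ for some $l\in[j,j+100k]$. Let $\mathsf l_R$ be the mass of the lost points of $R$.

\begin{lemm}\label{remainder}
Summing over the deep selected cubes,
\[
\int_T\sum_R\mathsf l_R\,dt\lessapprox\pp,\qquad\int_T\sum_R\|\tau_R\|\,dt\lesssim\frac Hk\,a\pp .
\]
\end{lemm}
\begin{proof}
The first bound follows from \eqref{margin}, since a pair leaves the sets $\cA_l$ only once.

Suppose that $P$ contains a point $x$ which is not lost. Unless $u\gtrsim J^{-20}$, genericity places $\pi_tB(x_P,u)$ in a dyadic cube of side $O(J^{20}u)$ which contains $\pi_tx$, and this cube has density at most $\Lambda$. So \eqref{growth} holds. By \eqref{grid}, the non-admissible children therefore contribute at most $\mathsf l_R$, up to a negligible error.

The cubes $Y$ with no interior point of $R$ above them also contribute negligibly. On the other cubes $(\mu_R)_{\bar t,2^{-k_*}\ell}\gtrsim1$, by \eqref{lower}. Moreover $(\mu_P)_{\bar t,2^{-k_*}\ell}\gtrsim\pi_{\bar t}\mu_P(Y)/|Y|$ on $Y$. By \eqref{superadd}, the mass lying over these cubes outside the assigned children is $\lesssim\mu(R)o_{k_*}(R,\bar t)$. We conclude by \eqref{cont}, \eqref{overlap} and \eqref{abig}.
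\end{proof}

\vspace{2mm}\noindent{\bf The test functions.}
Let $\widetilde\Phi(0)=0$ and $\widetilde\Phi'(b)=\log(1+\min(b,J^2))$, and let $\widetilde\cE$ be the corresponding entropy. Fix an integer $m\in(10k,70k]$. For a selected cube $R$, put $s=2^{-m}\ell(R)$ and $z=s(Z_1-Z_2)$. Below, $\Ex$ is the expectation in $Z_1,Z_2$.

Partition $T$ into dyadic cubes $I$ of side $J^{-20}2^{H-m}=J^{-20}s/\ell(P)$, with centers $t_I$. The point $\bar t$ is constant on each $I$. For $t\in I$ we define
\[
f_P(y)=\widetilde\Phi'\big((\nu_P)_{t_I,s}(y-(t-t_I)v_{x_P})\big),\qquad b_P=\delta_zf_P,\qquad b_R=\sum_Pb_P,
\]
\[
d_m(R)=\Ex\sum_P\int\delta_z\big[\widetilde\Phi'((\nu_P)_{t_I,s})\big]\,\delta_z(\nu_P)_{t_I,s}\,dy .
\]
Thus $b_P$ only moves by translation while $t$ stays in $I$. For children $P\neq P'$ of $R$, the support of $b_P$ misses those of $b_{P'}$ and $\delta_z(\nu_{P'})_{t,s}$. Since $\widetilde\Phi'$ is increasing and $1$-Lipschitz,
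\begin{equation}\label{bR}
|b_R|\lesssim N,\qquad\Ex\|b_R\|_2^2\le d_m(R)\lesssim N\mu(R).
\end{equation}
A selected cube $R$ is \emph{$m$-active} if the sum of $d_m(R')/\mu(R')$ over its strict ancestors with generation in $\cJ$ is at most $a$. This depends on $t$ only through $I$. Summing over the cubes of generation $j\in\cJ$, we set
\[
\Psi^*_{j,m}=\sum_{R\ m\text{-active}}b_R,\qquad\Psi_{j,m}=\sum_{R\ m\text{-active, deep}}b_R .
\]
By \eqref{lower}, each point of $\R^n$ is within $O(2^{-j})$ of the projections of at most $C\Lambda$ deep cubes of generation $j$. Hence, in each generation,
\begin{equation}\label{sup}
\sum_{R\text{ deep, selected}}|b_R|\lesssim N\Lambda .
\end{equation}

\section{An integral inequality and the conclusion of the proof}\label{s_concl}
We shall estimate from both sides the quantity
\[
\mathcal I=\sum_{j\in\cJ}\sum_m\Ex\int_T\int\Psi_{j,m}\;\delta_z\mu_{t,s}\,dy\,dt .
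\]
We first show that distant parts of the measure do not interact. Observe that, if two sets of diameter at most $\ell$ lie at distance $u\gg\ell$, then their projections come within $O(\ell)$ of each other for a set of $t$ of measure $\lesssim(\ell/u)^n$. This happens only if their $v$-coordinates differ by $\approx u$.

\begin{lemm}\label{far}
If $C_1$ is large enough then, for all $j$, $m$ and $z$,
\begin{gather}
\int_T\sum_{R\text{ deep, selected}}\Big|\int b_R\,\delta_z(\mu-\mu_R)_{t,s}\,dy\Big|\,dt\le J^{-5},\label{far1}\\
\int_T\|\Psi^*_{j,m}\|_2^2\,dt\le\int_T\sum_{R\ m\text{-active}}\|b_R\|_2^2\,dt+J^{-5},\label{far2}
\end{gather}
where $R$ runs over the cubes of generation $j$.
\end{lemm}
\begin{proof}
Let $r=2^{H/4}s$. Split $\mu$ into \emph{atoms} $\vartheta$, namely the restrictions of the pieces of scale $r$ to the dyadic cubes of side $r$. We use Lemma \ref{fourier} for $|\xi|\ge2^{H/8}/r$, and the bound $|e^{iz\cdot\xi}-1|\lesssim s|\xi|$ for the other frequencies. It follows that $\delta_z\vartheta_{t,s}$ has Fourier transform $O(2^{-cH}r^n)$, unless $t$ lies in a set of measure $O(2^{-cH})$ depending on $\vartheta$. By \eqref{sup}, the exceptional $t$ contribute $\lesssim2^{-cH}N\Lambda$ to \eqref{far1}.

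Fix an admissible $P\subset R$ and an atom outside $R$. Their distance is $u\ge2^{H/2}\ell(P)$. Partition $T$ into dyadic cubes $I'$ of side about $r/u$. Each of them lies in a single $I$. Suppose that $I'$ contains a non-exceptional $t'$. By \eqref{cont}, for $t\in I'$ the function $\vartheta_{t,s}$ is a translate of $\vartheta_{t',s}$, up to an $L^1$ error $O(2^{-k}r^n)$. Its displacement relative to $b_P$ is $O(r)$, and has density $O(r^{-n})$ when $t$ is uniform in $I'$. So only the restriction of $b_P$ to a ball of radius $Cr$ matters. The Cauchy-Schwarz inequality and Plancherel's theorem give
\[
\frac1{|I'|}\int_{I'}\Big|\int b_P\,\delta_z\vartheta_{t,s}\,dy\Big|\,dt\lesssim N2^{-cH}r^n .
\]
The cubes $I'$ on which this integral is not zero have total measure $\lesssim(\ell(P)/u)^n$. By \eqref{growth}, there are $\lesssim J^{22n}(u/r)^n$ atoms at distance about $u$ from $P$. Summing over the $O(J)$ dyadic values of $u$ and over $P$, we get $O(NJ^{22n+1}2^{-cH})$. This proves \eqref{far1}.

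For \eqref{far2}, take admissible children $P,P'$ of different cubes, at distance $u\ge2^{H/2}\ell(P)$. For $t\in I$, the function $g(t)=\int f_P\,b_{P'}$ depends only on $(t-t_I)(v_{x_P}-v_{x_{P'}})$. We extend it to all $t$ by the same formula. Then
\[
\int b_P\,b_{P'}\,dy=g(t+t_*)-g(t),\qquad\text{with }|t_*|\lesssim s/u .
\]
Hence the integral over $I$ is bounded by the integral of $|g|\lesssim N^2\ell(P)^n$ over the $|t_*|$-neighborhood of $\partial I$. For all $I$, the relevant part of the support of $g$ lies in a fixed union of balls of radius $\ell(P)/u$, of total measure $\lesssim(\ell(P)/u)^n$. In each ball those neighborhoods have relative measure
\[
\lesssim\frac{|t_*|}{\ell(I)}+\frac{s}{\ell(P)}\lesssim J^{20}2^{-H/2}.
\]
We sum over $P'$ using \eqref{lower} and \eqref{growth}, and then over $P$.
\end{proof}

\begin{lemm}\label{below}
$\mathcal I\gtrapprox a\pp$.
\end{lemm}
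\begin{proof}
We split $\mu=\sum_P\nu_P+\tau_R+(\mu-\mu_R)$. By \eqref{cont} and \eqref{far1}, up to a negligible error,
\begin{equation}\label{split}
\mathcal I=\int_T\sum_m\sum_{R\ m\text{-active, deep}}\Big(d_m(R)+\Ex\int b_R\,\delta_z(\tau_R)_{t,s}\,dy\Big)dt .
\end{equation}

We begin with the second term. Let $\tau'$ be the part of $\tau_R$ which is not lost, so that $\tau'_{t,s}\lesssim\Lambda$ for every $m$. The entropy of $J^{10}\tau'$ increases in total by $O(NJ^{10}\|\tau'\|)$ as $m$ varies. By \eqref{jensen} and the Cauchy-Schwarz inequality,
\[
\sum_m\big(\Ex\|\delta_z\tau'_{t,s}\|_1\big)^2\lesssim N\|\tau'\|\big(\|\tau'\|+J^{-10}\ell(R)^n\big).
\]
There are $60k$ values of $m$. So, by \eqref{bR}, \eqref{abig} and Lemma \ref{remainder}, the second term contributes to \eqref{split} at most
\begin{equation}\label{err}
CN\sqrt{kN}\,\frac Hk\,a\pp\le W^{-1/3}a\pp .
\end{equation}

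Now we consider the first term. For independent copies $b,b'$ of a random variable, convexity gives
\[
\Ex\widetilde\Phi(b)-\widetilde\Phi(\Ex b)\le\tfrac12\Ex\big[(\widetilde\Phi'(b)-\widetilde\Phi'(b'))(b-b')\big].
\]
Let $\nu=\sum_P\nu_P$. By \eqref{cont} and the separation of the supports, we get $d_m(R)\ge\widetilde\cE(\nu,t,s)-\widetilde\cE(\nu,t,2s)$, up to a negligible error. These differences telescope in $m$. At the coarsest width, $\widetilde\cE(\nu)\le\cE(\mu_R)$. At the finest one, $\widetilde\cE(\nu)\ge\widetilde\cE(\mu_R)-CN\|\tau_R\|$. There we also have $\cE(\mu_R)-\widetilde\cE(\mu_R)\lesssim k\,\mathsf l_R$, because lost points supply half of any density larger than $J^2$. So, up to a negligible error,
\begin{equation}\label{diag}
\sum_md_m(R)\ge\mu(R)\Gamma_{10k}(R,t)-CN\|\tau_R\|-Ck\,\mathsf l_R .
\end{equation}

Let $\mathcal T_t$ be the family of the selected cubes which are deep together with all their ancestors, and for which the sum of $\Delta_{10k}$ over the strict ancestors is at most $a$. Here ancestors have generation in $\cJ$. By \eqref{plateau} and \eqref{abig},
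\[
\int_T\sum_{R\in\mathcal T_t}\mu(R)\Delta_{10k}(R,t)\,dt\gtrsim W^{-1/10}N^{-2}a\pp .
\]
Since $\Delta_{10k}=2\Gamma_{10k}+h_{10k}-\Ex_{30k}h_{10k}$, the estimate \eqref{tele} gives the same lower bound for $\Gamma_{10k}$.

Along a branch of $\mathcal T_t$, the sum of $\Gamma_{10k}$ is at most $2a$. Either all the cubes of the branch are $m$-active for every $m$, and we use \eqref{diag}, or for some $m$ the sum of $d_m(R)/\mu(R)$ over its $m$-active cubes exceeds $a$. In both cases the active terms dominate half of the sum of $\Gamma_{10k}$, up to the errors in \eqref{diag}. By Lemma \ref{remainder}, these errors total at most $W^{-1/3}a\pp$. So the first term in \eqref{split} contributes $\gtrsim W^{-1/10}N^{-2}a\pp$, which absorbs \eqref{err}.
\end{proof}

\begin{lemm}\label{above}
$\mathcal I\lessapprox(a|\mathcal O|\,\Lambda\pp)^{1/2}+\Lambda\pp$.
\end{lemm}
\begin{proof}
We use a Calder\'on-Zygmund decomposition. Let $g_t$ be the function on $\cA_{j_0}$ obtained by averaging $\pi_t\mu$ on each stopped cube of generation in $(j_0,J]$, and on each cube of generation $J$ in $\cA_J$. Then $0\le g_t\le2^n\Lambda$ and $\int_T\|g_t\|_2^2\,dt\lesssim\Lambda\pp$.

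On $\cA_j$, the difference $\pi_t\mu-g_t$ is a sum of measures of mean zero on cubes $Y$ of generation larger than $j$. After applying $\delta_z\phi_s*$, each of them has $L^1$ norm $\lesssim\min(1,\ell(Y)/s)\,\pi_t\mu(Y)$. The sum of these coefficients over the relevant $j$ and $m$ is $O(k^2)$. By \eqref{sup}, this part contributes $\lessapprox\Lambda\pp$ to $\mathcal I$.

It remains to pair $\Psi_{j,m}$ with $\delta_z\phi_s*g_t$. The function $\Psi_{j,m}$ vanishes outside $\cA_j$ and equals $\Psi^*_{j,m}$ on $\cA_j^\circ$. The sets $\cA_j\setminus\cA_j^\circ$ contribute $\lessapprox\Lambda\pp$, by \eqref{margin} and \eqref{sup}. For each $m$, Plancherel's theorem gives $\sum_j\|\delta_z\phi_s*g_t\|_2^2\lesssim\|g_t\|_2^2$. Moreover, by \eqref{far2}, \eqref{bR} and the definition of active cubes,
\[
\sum_j\Ex\int_T\|\Psi^*_{j,m}\|_2^2\,dt\lesssim a|\mathcal O| .
\]
The lemma follows from the Cauchy-Schwarz inequality.
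\end{proof}

\subsection*{The conclusion of the proof of the Main Lemma}
Lemmas \ref{below} and \ref{above} give $a\pp\lessapprox(a|\mathcal O|\Lambda\pp)^{1/2}+\Lambda\pp$. By \eqref{abig}, the last term can be absorbed. Then \eqref{O} yields
\[
\pp_J\le\pp\lessapprox\Lambda|\mathcal O|/a\le\Lambda J^{-1+2\eta}.
\]
This proves the Main Lemma, and with it Theorem \ref{main_theorem}.

\section{The application to self-similar and regular sets}\label{s_appl}
\begin{proof}[Proof of Theorem \ref{thm_ss}]
Suppose first that $E$ is not contained in a hyperplane. Let $\mu$ be the self-similar measure with weights $r_i^n$. Its support is $E$, so its covariance is non-degenerate. Let $\mathcal W_j$ consist of the minimal words $\omega$ with ratio $r_\omega\le2^{-j}$. Let $\mu_\omega$ be $r_\omega^n$ times the image of $\mu$ under the corresponding similarity. This is an $n$-cascade, and Theorem \ref{main_theorem} applies.

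In general, the affine hull $L$ of $E$ is invariant under the similarities and has dimension larger than $n$. So \eqref{main_est} holds inside $L$, which we may take to be a linear subspace. For a random $V\in G(d,n)$, the plane $V'=P_LV$ is uniformly distributed among the $n$-planes of $L$, and $P_V=P_VP_{V'}$ on $L$. Outside an event of probability $O(r^c)$, the least singular value of $P_V|_{V'}$ is at least $\sqrt r$. In that case $\mathcal H^n(P_V(E(r)))\le\mathcal H^n(P_{V'}(E(\sqrt r)))$, and \eqref{main_est} follows.

Under the open set condition $\mathcal H^n(E)>0$, by \cite{Hu}, and \eqref{mattila} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ad}]
Assume $\diam E=1$, and let $\mu$ be the normalized restriction of $\mathcal H^n$ to $E$. By \cite[Appendix I]{Da}, there are nested partitions of $E$ whose cells of generation $j$ have diameter $\lesssim2^{-j}$ and contain a set $E\cap B(x,c2^{-j})$ with $x\in E$. We take as pieces the restrictions of $\mu$ to these cells. Given a hyperplane, $E\cap B(x,c2^{-j-1})$ contains a point at distance $\gtrsim2^{-j}$ from it. By AD-regularity, a fixed portion of the cell lies at such a distance. This is the required bound on the variance, so $\mu$ is an $n$-cascade.
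\end{proof}

\end{document}
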